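\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}

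\begin{document}

\title{On random walks by toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walks on $\R^d/\Z^d$, $d\ge2$, driven by finitely many integer matrices with arbitrary nonzero determinants. If the matrices act strongly irreducibly on $\CC^d$, and somewhat more generally, we show that the Haar measure is the only stationary measure without atoms, and hence the only such invariant measure. No entropy assumption is made. We also find the sharp Diophantine exponent which decides whether the walk from a given point equidistributes. Earlier results of this kind require all determinants to be $\pm1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Bourgain, Furman, Lindenstrauss and Mozes~\cite{BFLM} have shown that a finitely supported, strongly irreducible and proximal random walk on $\mathrm{SL}_d(\Z)$ equidistributes every irrational point of the torus $\TT^d=\R^d/\Z^d$. In particular, its only stationary measure without atoms is the Haar measure. Proximality has been removed by Benoist and Quint~\cite{BQ1} for stationary measures, and by He and de Saxc\'e~\cite{HS1} for equidistribution; see also~\cite{HS2}. These theorems are noncommutative counterparts of Furstenberg's conjecture on measures invariant under $x\mapsto2x$ and $x\mapsto3x$.

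The maps in Furstenberg's conjecture are not invertible, and this leads to the same problem for semigroups of \emph{endomorphisms} of $\TT^d$. Its topological form has been solved by Guivarc'h and Urban~\cite{GU}: the orbits of a strongly irreducible and proximal semigroup of nonsingular integer matrices are finite or dense. To the best of our knowledge, the problem for measures has remained open, even for invariant measures. Here we solve it, under a hypothesis weaker than that of~\cite{GU}. For example, if $\TT^4$ is the quotient of the real quaternions by the quaternions with integer coordinates, then a probability measure without atoms which is invariant under left multiplication by $1+2i$ and by $1+2j$ is the Haar measure.

The known results do not cover this situation. The theorem of~\cite{BQ2} allows $p$-adic groups, but it needs a semisimple Zariski closure, which is impossible once a determinant differs from $\pm1$. Eskin and Lindenstrauss~\cite{EsLi} dispense with semisimplicity, but work with real Lie groups, and the recent results of B\'enard and Zhang~\cite{BZ} concern diffeomorphisms. The theorems on commuting endomorphisms~\cite{EiLi,Rud} assume positive entropy. Finally, the method of~\cite{BFLM,HS1} runs the walk backwards and uses that this does not increase the number of small balls carrying the measure. Under an endomorphism $g$, however, each point has $|\det g|$ preimages.

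We control these preimages by exponential sums modulo high powers of the primes dividing the determinants. As in the work of Korobov~\cite{Kor}, the cancellation comes from expanding the powers of an element $p$-adically close to the identity as a series in the exponent. We construct such analytic families among the limits of products of a common length, independently at each prime and at the real place. The real family replaces the sum-product estimates of~\cite{BFLM,HS1}.

The plan of playing a large Fourier coefficient against a non-concentration estimate is that of~\cite{BFLM}. The use of almost orthogonality on a fibre goes back to Host~\cite{Host}, see also~\cite{Hoch}, and our use of martingale convergence is related to the drift argument of~\cite{BQ1}.

\subsection{Statement of results}
Let $d\ge2$ and let $\mu$ be a finitely supported probability measure on the set of nonsingular $d\times d$ integer matrices. Let $\Gamma$ be the semigroup generated by its support, and let $\langle\Gamma\rangle\subseteq\mathrm{GL}_d(\Q)$ be the group generated by $\Gamma$.

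We call $\Gamma$ \emph{admissible} if all subgroups of finite index in $\langle\Gamma\rangle$ span the same $\Q$-algebra $\cA\subseteq\mathrm M_d(\Q)$, and this algebra has centre $\Q$ and acts irreducibly on $\Q^d$.

By Burnside's theorem, the case $\cA=\mathrm M_d(\Q)$ occurs exactly when $\Gamma$ is strongly irreducible on $\CC^d$, that is, preserves no finite union of nonzero proper subspaces. This holds if $\Gamma$ is strongly irreducible on $\R^d$ and contains a proximal matrix. Indeed, the commutant of a subgroup of finite index is then a real division algebra preserving a line, so it equals $\R$.

For a Borel probability measure $\nu$ on $\TT^d$ we put
$$
\mu*\nu=\sum_g\mu(g)\,g_*\nu,
$$
and we say that $\nu$ is \emph{stationary} if $\mu*\nu=\nu$. The points of $\Q^d/\Z^d$ are called rational.

\begin{theorem}\label{thm:stat}
If $\Gamma$ is admissible, then every stationary measure on $\TT^d$ is a convex combination of the Haar measure and a stationary measure concentrated on the rational points.
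\end{theorem}

Since invariant measures are stationary, we obtain the following.

\begin{cor}\label{cor:inv}
If $\Gamma$ is admissible, then the Haar measure is the only $\Gamma$-invariant probability measure on $\TT^d$ without atoms.
\end{cor}

The example above is a special case. No positive power of $1+2i$ or $1+2j$ is real, so every subgroup of finite index spans the rational quaternions.

We now turn to equidistribution, where irrationality of the starting point is no longer enough. Let $g_1,g_2,\ldots$ be independent matrices with law $\mu$, and put
$$
G_n=g_1\cdots g_n.
$$
For a place $v$ of $\Q$, let $|\cdot|_v$ denote the maximum norm on $\Q_v^d$ and the corresponding operator norm. The top Lyapunov exponents are
\begin{equation}\label{eq:lyap}
\lambda_v=\lim_{n\to\infty}\frac1n\EE\log|G_n|_v=\inf_{n\ge1}\frac1n\EE\log|G_n|_v .
\end{equation}
For a prime $p$ we have $\lambda_p\le0$, with equality exactly when no element of $\Gamma$ vanishes modulo $p$. We put
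$$
\lambda=\lambda_\infty+\sum_p\lambda_p
\qquad\text{and}\qquad
Q_n=\prod_pp^{\lceil-n\lambda_p/\log p\rceil}.
$$
Thus $Q_n$ models the greatest common divisor of the entries of $G_n$. For admissible $\Gamma$ we have $\lambda>0$, see Lemma~\ref{lem:pos}. Writing $\|\cdot\|$ for the distance to $\Z^d$ in the maximum norm, we define
$$
\omega(x)=\sup_{q\in\N}\,\limsup_{n\to\infty}\frac{-\log\|qQ_nx\|}{n}\in[0,\infty]
\qquad(x\in\TT^d).
$$

\begin{theorem}\label{thm:equi}
Let $\Gamma$ be admissible and $x\in\TT^d$. The measures $\mu^{*n}*\delta_x$ converge weakly to the Haar measure if $\omega(x)<\lambda$, and do not converge to it if $\omega(x)>\lambda$.
\end{theorem}

\begin{cor}\label{cor:equi}
Let $\Gamma$ be admissible. The measures $\mu^{*n}*\delta_x$ converge to the Haar measure for every irrational $x$ if and only if the entries of every matrix in $\Gamma$ have greatest common divisor $1$. In all cases they converge to it if $x$ has an irrational algebraic coordinate.
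\end{cor}

We remark that, in contrast to~\cite{BFLM,HS1}, we obtain no rate of convergence. We also do not treat the borderline case $\omega(x)=\lambda$, or algebras $\cA$ with a larger centre. Noncommutativity is essential in Lemma~\ref{lem:family}, so the method says nothing about commuting maps.

\section{Preliminaries}

\subsection{Notation}
From now on $\Gamma$ is admissible. The algebra $\cA$ has a faithful simple module, so it is central simple, and $\cA\ne\Q$ because $d\ge2$. Hence $\cA\otimes\CC\cong\mathrm M_{d_0}(\CC)$ with $d_0\ge2$, and each algebra $\cA_v=\cA\otimes\Q_v$ is simple.

Let $\Gamma_n$ be the support of $\mu^{*n}$, let $\Delta$ be the product of $|\det g|$ over $g\in\Gamma_1$, and let $S$ consist of $\infty$ and the primes dividing $\Delta$. The letter $v$ denotes an element of $S$, and $p$ a prime in $S$. The exponents~\eqref{eq:lyap} vanish outside $S$. We fix $C_0\ge3$ with
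$$
|g|_v,\ |g^{-1}|_v\le C_0\qquad(g\in\Gamma_1,\ v\in S).
$$
Implied constants may depend on $\mu$, and any further dependence is indicated. Note that $Q_n\mid Q_{n+1}$ and
\begin{equation}\label{eq:Qn}
Q_n\asymp e^{(\lambda_\infty-\lambda)n}.
\end{equation}

Points are columns and frequencies $a\in\Z^d$ are rows. We put $\e(t)=\exp(2\pi it)$ and
\begin{equation}\label{eq:F}
\widehat\nu(a)=\int\e(ax)\,d\nu(x),\qquad F_n(x)=\EE\,\e(aG_nx),
\end{equation}
where the frequency in $F_n$ is always clear from the context.

\subsection{Boxes}
Let $V=\prod_{v\in S}\Q_v^d$, and let $\cO=\{0\}\times\prod_p\Z_p^d\subseteq V$. Writing $\{\cdot\}_p$ for the $p$-adic fractional part, we define
$$
\Pi:V\to\TT^d,\qquad \Pi(\zeta)=\zeta_\infty-\sum_p\{\zeta_p\}_p .
$$
This is a surjective homomorphism which commutes with integer matrices. Its kernel is $\Z[1/\Delta]^d+\cO$, where the first summand is embedded diagonally. We call $\zeta$ a \emph{lift} of $\Pi(\zeta)$. With $\psi_\infty(t)=\e(t)$ and $\psi_p(t)=\e(-\{t\}_p)$ we have
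\begin{equation}\label{eq:char}
\e(a\Pi(\zeta))=\prod_v\psi_v(a\zeta_v)\qquad(a\in\Z^d).
\end{equation}

A \emph{box} is specified by radii $r_\infty>0$ and $r_p\ge1$, and is the set
$$
\cB=\{\zeta\in V:~|\zeta_v|_v\le r_v\text{ for all }v\}.
$$
We put $|\cB|=\prod_vr_v$, and for $R\ge1$ we write $\cB[R]$ for the box with radii $Rr_v$. Observe that $\cB+\cO=\cB$, and that $g\cO\subseteq\cO$ for $g\in\Gamma$.

\begin{lemma}\label{lem:box}
Let $\cB$ be a box and $z\in\TT^d$.
\begin{itemize}
\item[(i)] If $g\in\Gamma$ and $gz\in\Pi(\cB)$, then $z$ has a lift $\zeta$ with $g\zeta\in\cB$.
\item[(ii)] If $|\cB|<1/2$, then any two lifts of $z$ in $\cB$ differ by an element of $\cO$.
\item[(iii)] The box $\cB[R]$ is covered by $O(R^{d\#S})$ translates of $\cB$.
\end{itemize}
\end{lemma}

\begin{proof}
In~(i), any lift $\zeta'$ satisfies $g\zeta'\in\cB+y$ with $y\in\Z[1/\Delta]^d$, and we take $\zeta=\zeta'-g^{-1}y$. In~(ii), the difference lies in $y+\cO$ with $y\in\Z[1/\Delta]^d$ and $\prod_v|y|_v\le2|\cB|<1$, so $y=0$ by the product formula. Part~(iii) holds separately at each place.
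\end{proof}

\subsection{Products of random matrices}
The results of this subsection are of a classical type, see~\cite{BQbook}. We prove them in the form we need. The first is a variant of the maximal mass argument of Furstenberg~\cite{Fur}.

\begin{lemma}\label{lem:escape}
As $n\to\infty$ we have $\PP(G_n\in W)\to0$, uniformly over proper linear subspaces $W$ of $\cA$.
\end{lemma}

\begin{proof}
Let $\beta_r(n)$ be the supremum of $\PP(G_n\in W)$ over $\dim W\le r$. It is nonincreasing in $n$, because
\begin{equation}\label{eq:avg}
\PP(G_{n+j}\in W)=\sum_{h\in\Gamma_j}\mu^{*j}(h)\,\PP(G_n\in h^{-1}W).
\end{equation}
Suppose that the lemma fails, and take the least $r$ for which $\beta=\lim_n\beta_r(n)$ is positive. Then $1\le r<\dim\cA$. For $\dim W=r$ we put
$$
\cF_j(W)=\{h^{-1}W:~h\in\Gamma_j\}.
$$

Fix $j$, and for each large $n$ choose $W$ of dimension $r$ with $\PP(G_{n+j}\in W)=\beta+o(1)$. By~\eqref{eq:avg}, each member of $\cF_j(W)$ contains $G_n$ with probability $\beta+o(1)$. By the minimality of $r$, the intersection of two distinct members contains $G_n$ with probability $o(1)$. Hence for every $j$ there is a subspace $W$ which meets $\Gamma$ and satisfies $\#\cF_j(W)\le1/\beta$.

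The last inequality defines a Zariski closed subset of the Grassmannian. These subsets decrease with $j$, since
\begin{equation}\label{eq:union}
\cF_{j+i}(W)=\bigcup_{h\in\Gamma_i}h^{-1}\cF_j(W),
\end{equation}
and therefore they stabilise. So one subspace $W$ meeting $\Gamma$ works for all $j$. Let $\cF$ be one of the sets $\cF_j(W)$ of the largest cardinality. By~\eqref{eq:union}, the set $h^{-1}\cF$ is the same for all $h\in\Gamma_i$. In particular, $(gh)^{-1}\cF=(hg)^{-1}\cF$, so that $ghg^{-1}h^{-1}$ permutes $\cF$ for all $g,h\in\Gamma$.

The Zariski closure $\mathbf G$ of $\Gamma$ in $\mathrm{GL}_{d_0}(\CC)$ is a group, and by density all its commutators permute the complexified members of $\cF$. The derived group $\mathbf H$ of its identity component $\mathbf G^0$ is connected, so it fixes each member. By admissibility $\mathbf G^0$ spans $\mathrm M_{d_0}(\CC)$. Thus it is reductive with scalar centre, and $\mathbf G^0\subseteq\CC^*\mathbf H$. Consequently $\mathbf H$ also spans $\mathrm M_{d_0}(\CC)$, and the members of $\cF$ are proper left ideals. This is impossible, as they contain invertible elements.
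\end{proof}

\begin{lemma}\label{lem:generic}
Let $\eps>0$. For every sufficiently large $\ell$ there is $\delta\in(0,1)$ with the following property. If $h$ has law $\mu^{*\ell}$, then for any $v\in S$, $f,f'\in\cA_v$ and $y\in\Q_v^d$, each of the inequalities
$$
|fhf'|_v\ge\delta|f|_v|f'|_v,\qquad |fhy|_v\ge\delta|f|_v|y|_v
$$
holds with probability at least $1-\eps$. For a nonzero $a\in\Z^d$ the same is true of the inequality $|ahy|_v\ge\delta|y|_v$, with $\delta$ depending also on $a$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:escape}, for large $\ell$ every set $E\subseteq\Gamma_\ell$ of probability greater than $\eps$ spans $\cA$. Let $f,f',y$ be nonzero. Since $\cA_v$ is simple, we have $f\cA_vf'\ne0$ and $f\cA_vy\ne0$. Since $\cA$ is irreducible, $a\cA$ consists of all rational rows, and so $a\cA_vy\ne0$. By compactness, for a suitable $\delta$ independent of $f,f',y$, each inequality holds for at least one $h\in E$. There are finitely many sets $E$, so one $\delta$ serves for all of them. The set where an inequality fails therefore has probability at most $\eps$.
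\end{proof}

We recall the theorem of Furstenberg and Kesten~\cite{FK}, which is a case of the subadditive ergodic theorem and holds at every place: almost surely,
\begin{equation}\label{eq:FK}
\log|G_n|_v=(\lambda_v+o(1))n.
\end{equation}

\begin{lemma}\label{lem:LD}
For each $\eta>0$ there is $c>0$ such that, uniformly over $v\in S$ and $y\in\Q_v^d$,
$$
\PP\left(|G_ny|_v<e^{(\lambda_v-\eta)n}|y|_v\right)\ll_\eta e^{-cn}.
$$
\end{lemma}

\begin{proof}
We may assume that $y\ne0$. Writing $G_N=G_{N-\ell}h$ and using Lemma~\ref{lem:generic}, we obtain
$$
\EE\log\frac{|G_Ny|_v}{|y|_v}\ge\EE\log|G_{N-\ell}|_v+\log\delta-2\eps N\log C_0.
$$
For small $\eps$ and a large fixed $N$, the right-hand side is at least $(\lambda_v-\eta/2)N$. Now apply $G_n$ to $y$ in blocks of $N$ factors. The increments of the logarithm of the norm are bounded, and their conditional means are at least $(\lambda_v-\eta/2)N$. The result follows from Azuma's inequality.
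\end{proof}

\begin{lemma}\label{lem:pos}
We have $\lambda>0$, and hence $\lambda_\infty>0$.
\end{lemma}

\begin{proof}
We use Furstenberg's theorem~\cite{Fur} over local fields, see~\cite[Chapter~4]{BQbook}. It states that if a finitely supported probability measure on $\mathrm{GL}(U)$ generates a strongly irreducible semigroup with unbounded image in $\mathrm{PGL}(U)$, then its top Lyapunov exponent is strictly greater than the mean of $(\dim U)^{-1}\log|\det g|$.

The space $\Q_v^d$ is a direct sum of copies of a simple $\cA_v$-module $U$, on which $\Gamma$ is strongly irreducible by admissibility. Hence the trivial inequality
$$
\lambda_v\ge d^{-1}\EE\log|\det g_1|_v
$$
is strict unless $|g|_v\ll|\det g|_v^{1/d}$ on $\Gamma$. The right-hand sides sum to zero over $v\in S$. So if $\lambda\le0$, then $\prod_v|g|_v\ll1$ on $\Gamma$. This product is the real norm of the primitive integer matrix proportional to $g$. Thus $\Gamma$ lies in finitely many lines, contrary to Lemma~\ref{lem:escape}.
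\end{proof}

\subsection{Non-concentration of limit measures}
We first show that a walk which ends in a small box has most likely been near zero from the start. This plays the role of the drift functions in~\cite{BQ1,EM}.

Given $0<\eta<\lambda/\#S$ and a box $\cB$ with radii $r_v$, let $\cB_n$ be the box with radii $r_ve^{-(\lambda_v-\eta)n}$. It is a box because $\lambda_p\le0$, and $|\cB_n|$ decreases to zero.

\begin{lemma}\label{lem:back}
There are $C,\alpha>0$, depending only on $\mu$ and $\eta$, with the following property. Let $\cB$ be a box, $z\in\TT^d$ and $n\ge\log(1/|\cB|)$. Outside an event of probability at most $C|\cB|^\alpha$, every lift $\zeta$ of $z$ with $G_n\zeta\in\cB$ belongs to $\cB_n$.
\end{lemma}

\begin{proof}
Put $C_1=C_0e^{\lambda_\infty}$, so that $g^{-1}\cB_j[R]\subseteq\cB_{j+1}[C_1R]$ for $g\in\Gamma_1$. Let $j_0$ be the largest integer with $C_1^{j_0\#S}|\cB|<1/2$. Then $j_0\le n$, and by increasing $C$ we may assume that $j_0\ge1$. Put
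$$
\cB_j^+=\cB_j[C_1^{j_0}]\qquad\text{and}\qquad z_j=g_{j+1}\cdots g_nz.
$$
Whenever $z_j$ has a lift in $\cB_j^+$, we select one such lift $\zeta_j^*$, depending only on $j$ and $z_j$. The matrix $G_j$ is independent of $z_j$. By Lemma~\ref{lem:LD}, outside an event of probability $O_\eta(e^{-cj_0})=O_\eta(|\cB|^\alpha)$, all the selected lifts satisfy
\begin{equation}\label{eq:expand}
|G_j\zeta^*_{j,v}|_v\ge e^{(\lambda_v-\eta)j}|\zeta^*_{j,v}|_v\qquad(j_0\le j\le n,\ v\in S).
\end{equation}

Assume~\eqref{eq:expand}, let $\zeta$ be as in the statement, and put $\zeta_j=g_{j+1}\cdots g_n\zeta$. Since $\zeta_0\in\cB$, we have $\zeta_{j_0}\in\cB_{j_0}^+$. Suppose that $\zeta_j\in\cB_j^+$ for some $j\ge j_0$. By Lemma~\ref{lem:box}(ii) we have $\zeta_j-\zeta_j^*\in\cO$, and so $G_j\zeta_j^*\in\cB$. Now~\eqref{eq:expand} gives $\zeta_j^*\in\cB_j$, whence $\zeta_j\in\cB_j$. If $j<n$, this implies $\zeta_{j+1}\in\cB_{j+1}^+$. By induction, $\zeta=\zeta_n\in\cB_n$.
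\end{proof}

We call a sequence $\nu_0,\nu_1,\ldots$ of probability measures on $\TT^d$ \emph{regular} if $\nu_j=\mu*\nu_{j+1}$ for all $j$, and there are $C,\alpha>0$ such that
\begin{equation}\label{eq:frost}
\nu_j(y+\Pi(\cB))\le C|\cB|^\alpha
\end{equation}
for all $j$, all $y\in\TT^d$ and all boxes $\cB$.

\begin{proposition}\label{prop:regular}
Let $x\in\TT^d$, let $0<\kappa<\lambda$, and let $\cN\subseteq\N$ be infinite. Suppose that for each $q\in\N$ and all sufficiently large $n\in\cN$ we have
\begin{equation}\label{eq:dioph}
\|qQ_mx\|\ge e^{-(\lambda-\kappa)m}\qquad(n\le m\le(1+\kappa)n).
\end{equation}
Then every weak limit point of $\mu^{*n}*\delta_x$, as $n\to\infty$ in $\cN$, is the first term of a regular sequence.
\end{proposition}

\begin{proof}
By a diagonal argument we find $n_i\in\cN$ such that all the limits
$$
\nu_j=\lim_{i\to\infty}\mu^{*(n_i-j)}*\delta_x
$$
exist and $\nu_0$ is the given limit point. Clearly $\nu_j=\mu*\nu_{j+1}$.

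Choose $0<\vartheta\le\kappa$ with $\vartheta\lambda_\infty\le\kappa/4$. Then choose $0<\eta<\lambda/\#S$ such that $\eta\le\kappa/4$, and $\eta\le\vartheta|\lambda_p|$ whenever $\lambda_p<0$. Let $C$ and $\alpha$ be given by Lemma~\ref{lem:back}.

Fix $j$, $y$, a box $\cB$ and $\eps>0$. By Lemma~\ref{lem:escape} we may fix $\ell$ such that $\mu^{*\ell}$ gives mass at most $\eps$ to every proper subspace of $\cA$. In the rest of this proof, implied constants may depend on everything except $i$. Put $n=n_i-j-\ell$ and $\cB'=\cB[4]$. After passing to a subsequence, the limits
$$
\rho(h,h')=\lim_{i\to\infty}\PP\left(G_n(h-h')x\in\Pi(\cB')\right)\qquad(h,h'\in\Gamma_\ell)
$$
exist. The set $y+\Pi(\cB)$ lies in the interior of $y+\Pi(\cB[2])$, and differences of points of the latter set lie in $\Pi(\cB')$. Applying the Cauchy--Schwarz inequality to the average over $G_n$, we obtain
\begin{equation}\label{eq:pairs}
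\nu_j(y+\Pi(\cB))^2\le\sum_{h,h'\in\Gamma_\ell}\mu^{*\ell}(h)\mu^{*\ell}(h')\rho(h,h').
\end{equation}

Call $(h,h')$ exceptional if $\rho(h,h')>C|\cB'|^\alpha$, and for such a pair put $z=(h-h')x$. By Lemmas~\ref{lem:box}(i) and~\ref{lem:back}, with probability bounded away from zero, $z$ has a lift $\zeta\in\cB'_n$ with $G_n\zeta\in\cB'$. For large $i$ a lift in $\cB'_n$ is unique modulo $\cO$. We may therefore take $\zeta$ to be nonrandom, depending on $i$, with
$$
\zeta\in\cB'_n\qquad\text{and}\qquad\PP(G_n\zeta\in\cB')\gg1.
$$

Put $m=\lfloor(1+\vartheta)n_i\rfloor$. If $\lambda_p<0$, then
$$
|\zeta_p|_p\ll e^{-(1+\vartheta)\lambda_pn}\ll|Q_m|_p^{-1}.
$$
If $\lambda_p=0$, then $|g|_p=1$ for all $g\in\Gamma$. Lemma~\ref{lem:generic}, applied to a bounded number of the last factors of $G_n$, shows that $|G_n\zeta_p|_p\gg|\zeta_p|_p$ with probability as close to $1$ as we wish. Hence $|\zeta_p|_p\ll1$ in this case. Thus there is $q\in\N$, independent of $i$, with $qQ_m\zeta_p\in\Z_p^d$ for all $p$. By~\eqref{eq:Qn} and our choice of $\vartheta$ and $\eta$,
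\begin{equation}\label{eq:zsmall}
\|qQ_mz\|\le qQ_m|\zeta_\infty|_\infty\ll e^{(\lambda_\infty-\lambda)m-(\lambda_\infty-\eta)n}\ll e^{-(\lambda-\kappa/2)m}.
\end{equation}

Suppose that, for some $h'$, the set $E$ of $h$ for which $(h,h')$ is exceptional has probability greater than $\eps$. Then $E$ spans $\cA$, so the differences $h-h'$ with $h\in E$ span a subspace of codimension at most one. The algebra $\cA$ has no left ideal of codimension one, since it has no one-dimensional module. Therefore
$$
q'I=\sum_{h\in E}c_h(h-h')
$$
for some $q'\in\N$ and integer matrices $c_h$. Now~\eqref{eq:zsmall} gives $\|q''Q_mx\|\ll e^{-(\lambda-\kappa/2)m}$ for a fixed $q''\in\N$, which contradicts~\eqref{eq:dioph}.

Hence the right-hand side of~\eqref{eq:pairs} is at most $C|\cB'|^\alpha+\eps$. As $\eps$ is arbitrary, we obtain~\eqref{eq:frost} with the exponent $\alpha/2$.
\end{proof}

\subsection{Analytic families of products}
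The next lemma is the source of all cancellation in this paper. At the real place it is related to the non-arithmeticity results of~\cite{Ben,GU}. We need the products to have a common length, and the parameters at different places to be independent.

\begin{lemma}\label{lem:family}
There are idempotents $P_v\in\cA_v$ and nonzero elements $\xi_v\in P_v\cA_vP_v$, with $|\xi_p|_p\le p^{-2}$, such that the curves
$$
\gamma_v(t)=P_v\exp(t\xi_v)\qquad(t\in\Q_v,\ |t|_v\le1)
$$
have the following property. Given $\eps>0$ and parameters $t_{i,v}$ for $1\le i\le J$ and $v\in S$, there are $N\in\N$, scalars $s_v\in\Q_v^*$ and matrices $w_1,\ldots,w_J\in\Gamma_N$ with
$$
|s_vw_i-\gamma_v(t_{i,v})|_v<\eps\qquad(1\le i\le J,\ v\in S).
$$
\end{lemma}

\begin{proof}
Put $\cZ=\prod_v\Q_v^*$, embed $\Gamma$ diagonally, and let $\Sigma$ be the closure of $\cZ\Gamma$ in $\prod_v(\cA_v\setminus\{0\})$. The space $\Sigma/\cZ$ is compact. A product of elements of $\Sigma$ lies in $\Sigma$ provided that none of its components vanishes.

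\smallskip
\emph{Step 1: an idempotent.}
Take $f\in\Sigma$ for which the sum of the ranks of the components is minimal. By Lemma~\ref{lem:generic} there is $h\in\Gamma$ with $f_vhf_v\ne0$ for all $v$. Replacing $f$ by $fh$, we have $f^2\in\Sigma$, and so $f_v^2$ and $f_v$ have the same rank. Let $P_v$ be the projection onto the image of $f_v$ along its kernel. It is a polynomial in $f_v$, so it lies in $\cA_v$. Put $P=(P_v)_v$ and
$$
\cG=\{f'\in\Sigma:~f'=Pf'P\},\qquad \cU_v=(P_v\cA_vP_v)^\times,\qquad \cU=\prod_v\cU_v.
$$
The set $\cG$ contains $f$, and by minimality it is contained in $\cU$. Thus $\cG/\cZ$ is a nonempty compact subsemigroup of the topological group $\cU/\cZ$, and hence a subgroup. So $\cG$ is a closed subgroup of $\cU$, and $P\in\Sigma$.

\smallskip
\emph{Step 2: if $U$ is an open neighbourhood of $P$ in $\Sigma$, then $\Gamma\cap\cZ U$ spans $\cA$.}
Suppose that this set lies in a proper subspace $W$. For $\delta>0$ let
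$$
\Sigma_\delta=\{f\in\Sigma:~|P_vf_vP_v|_v\ge\delta|f_v|_v\text{ for all }v\}.
$$
For $f\in\Sigma_\delta$ we have $PfP\in\cG$ and $Pf(PfP)^{-1}=P$, the inverse being taken in $\cG$. Approximating $P$ and $(PfP)^{-1}$ by elements of $\cZ\Gamma$, we find $u,u'\in\Gamma$ such that $uf'u'\in\cZ U$ for all $f'\in\Sigma$ near $f$. Since $\Sigma_\delta/\cZ$ is compact, the set $\Gamma\cap\Sigma_\delta$ is covered by finitely many proper subspaces $u^{-1}W(u')^{-1}$. By Lemma~\ref{lem:escape}, $\PP(G_n\in\Sigma_\delta)\to0$.

On the other hand, write $G_n=hG'h'$, where $h$ and $h'$ consist of $\ell$ factors each. Apply Lemma~\ref{lem:generic} to $P_vhG'$ and then to $(P_vhG')h'P_v$. For suitable $\ell$ and $\delta$ this gives $\PP(G_n\in\Sigma_\delta)\ge1/2$ for all $n\ge2\ell$, a contradiction.

\smallskip
\emph{Step 3: a nondiscrete group.}
Let $\cR$ be the closure in $\Sigma\times\Sigma$ of the set
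$$
\{(sw,sw'):~s\in\cZ,\ N\in\N,\ w,w'\in\Gamma_N\}.
$$
It is symmetric and contains the diagonal. As long as no zero components arise, it is closed under multiplication, and it contains $(ff',f'f)$ for $f,f'\in\Sigma$. It follows that
$$
\cK=\{\gamma\in\cG:~(P,\gamma)\in\cR\}
$$
is a closed subgroup of $\cU$; for inverses, multiply $(\gamma,P)$ by $(\gamma^{-1},\gamma^{-1})$. Moreover, if $f,f'\in\Sigma$ are close to $P$, then
$$
\gamma=(Pff'P)^{-1}Pf'fP
$$
belongs to $\cK$ and is close to $P$.

Fix $v$. After an extension of scalars, $\cA_v$ is a matrix algebra of degree $d_0\ge2$, and its additive commutators span the matrices of trace zero. Hence the bilinear map $(X,Y)\mapsto P_v(XY-YX)P_v$ is nonzero on $\cA_v$. By Step~2, it is nonzero at $(f_v,f'_v)$ for some $f,f'\in\Sigma$ arbitrarily close to $P$. So $\cK$ contains elements $\gamma$ arbitrarily close to $P$ with $\gamma_v\ne P_v$.

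\smallskip
\emph{Step 4: separation of the places.}
Let $\cK_v$ be the group of those elements of $\cK$ which agree with $P$ at all places other than $v$. We view it as a closed subgroup of $\cU_v$. We claim that each $\gamma\in\cK$ sufficiently close to $P$ satisfies $\gamma_v\in\cK_v$ for all $v$. This is a standard fact, compare~\cite{Rat}, and we recall the argument. It uses that the identity of $\cU_p$ has a basis of neighbourhoods which are pro-$p$ groups.

Suppose that $\gamma^{(i)}\to P$ in $\cK$ and $\gamma^{(i)}_\infty\notin\cK_\infty$. After multiplying by elements of $\cK_\infty$ which tend to $P$, we may assume that $\gamma^{(i)}_\infty=P_\infty\exp Y_i$, where $Y_i\to0$ and the $Y_i$ are nonzero elements of a fixed complement to the Lie algebra of $\cK_\infty$. Along a subsequence, $Y_i/|Y_i|_\infty$ tends to a nonzero element $Y$ of this complement. For $t\in\R$, the powers of $\gamma^{(i)}$ with exponents $\lfloor t/|Y_i|_\infty\rfloor$ tend to $P_\infty\exp(tY)$ at the real place and to $P_p$ at each prime. Thus $Y$ lies in the Lie algebra of $\cK_\infty$, which is absurd.

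Therefore $\gamma_\infty\in\cK_\infty$ for $\gamma$ near $P$, and the non-archimedean part of $\gamma$ lies in $\cK$. This part belongs to a product of pro-$p$ groups for distinct primes $p$. By the Chinese remainder theorem, each of its components is a limit of its powers. This proves the claim.

By Step~3, no group $\cK_v$ is discrete. So $\cK_\infty$ contains a nontrivial one-parameter subgroup $\gamma_\infty(t)$. Similarly, $\cK_p$ contains an element $P_p\exp\xi_p$ with $0<|\xi_p|_p\le p^{-2}$, and with it the closure $\{\gamma_p(t):t\in\Z_p\}$ of its powers.

\smallskip
\emph{Step 5: a common length.}
The elements $k_i=(\gamma_v(t_{i,v}))_v$ lie in $\cK$. We approximate each pair $(P,k_i)$ by a pair $(s^{(i)}u_i,s^{(i)}u_i')$ with $s^{(i)}\in\cZ$ and $u_i,u_i'\in\Gamma_{N_i}$. If the approximations are close enough, then
$$
N=\sum_iN_i,\qquad s=\prod_is^{(i)},\qquad w_i=u_1\cdots u_{i-1}u_i'u_{i+1}\cdots u_J
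$$
have the required property.
\end{proof}

\subsection{Bounds on exponential sums}
For a linear form $L$ on $\cA_v$ we write $|L|_v$ for its operator norm. In the next two lemmas it is important that the lower thresholds $R_0$ and $R_1$ do not depend on the upper threshold $R$.

\begin{lemma}\label{lem:osc}
For any $\delta,\eps>0$ there is $R_0$ with the following property. For every $R\ge1$ there are $N\in\N$, scalars $s_v\in\Q_v^*$ and a probability measure $\sigma$ on $\Gamma_N$ such that
\begin{equation}\label{eq:size}
1/2\le|s_vw|_v\le2|P_v|_v\qquad(v\in S,\ \sigma(w)>0)
\end{equation}
and
$$
\left|\sum_w\sigma(w)\prod_v\psi_v(L_v(s_vw))\right|\le\eps
$$
whenever the linear forms $L_v:\cA_v\to\Q_v$ satisfy $|L_v|_v\le R$ for all $v$, and
\begin{equation}\label{eq:large}
|L_v(\xi_v)|_v\ge\max\{\delta|L_v|_v,R_0\}
\end{equation}
for at least one $v$.
\end{lemma}

\begin{proof}
By the exponential series, there are closed balls $D_v\subseteq\Q_v$ centred at $0$, depending on $\delta$, such that for $t,t'\in D_v$ we have $|\gamma_v(t)-P_v|_v\le1/4$ and
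$$
|\gamma_v(t)-\gamma_v(t')-(t-t')\xi_v|_v\le\tfrac12\delta|t-t'|_v .
$$
Let $v$ satisfy~\eqref{eq:large}, and put $\varphi(t)=L_v(\gamma_v(t))$ and $b=L_v(\xi_v)$. Then
$$
|\varphi(t)-\varphi(t')-b(t-t')|_v\le\tfrac12|b|_v|t-t'|_v .
$$
If $v=p$, then $\varphi$ multiplies all distances in $D_p$ by exactly $|b|_p$. It therefore maps the uniform measure on $D_p$ to the uniform measure on the ball $\varphi(0)+bD_p$. For large $R_0$ this ball has radius greater than $1$, and the mean of $\psi_p\circ\varphi$ vanishes. If $v=\infty$, then $|\varphi'|\ge|b|/2$ and $|\varphi''|\ll|b|/\delta$. Integration by parts shows that the mean of $\psi_\infty\circ\varphi$ over $D_\infty$ is $O_\delta(1/R_0)$.

Thus, for a suitable $R_0$, the mean of $\prod_v\psi_v(L_v(\gamma_v(t_v)))$ over $\prod_vD_v$ is at most $\eps/2$ in absolute value. For a given $R$, the functions $f\mapsto\prod_v\psi_v(L_v(f_v))$ with $|L_v|_v\le R$ are uniformly equicontinuous. We may therefore replace the mean by a finite Riemann sum, and then replace its points by the approximations from Lemma~\ref{lem:family}, with a total error of at most $\eps/2$ for all these functions. If the approximations are within $1/4$, then~\eqref{eq:size} also holds, since $|P_v|_v\ge1$.
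\end{proof}

Given a nonzero $a\in\Z^d$, an integer $\ell$, data $N,s_v,\sigma$ as above, and matrices $A,B\in\Gamma\cup\{I\}$, we define
\begin{equation}\label{eq:Phi}
\Phi_{A,B}(x)=\EE\,\e(ah_1Ah_2wh_3Bh_4x)\qquad(x\in\TT^d).
\end{equation}
Here $h_1,\ldots,h_4$ have law $\mu^{*\ell}$, the matrix $w$ has law $\sigma$, and all five are independent. We also put
$$
\|\zeta\|_{A,B}=\max_v\frac{|A|_v|B|_v}{|s_v|_v}\,|\zeta_v|_v\qquad(\zeta\in V).
$$

\begin{lemma}\label{lem:decay}
Let $a\ne0$ and $0<\tau<1$. For every sufficiently large $\ell$ there is $R_1\ge1$ with the following property. For every $R\ge1$ one can choose $N,s_v,\sigma$ satisfying~\eqref{eq:size} such that, for all $A,B\in\Gamma\cup\{I\}$,
$$
|\Phi_{A,B}(\Pi(\zeta))|\le\tau^2/2\qquad\text{whenever}\qquad R_1\le\|\zeta\|_{A,B}\le R.
$$
\end{lemma}

\begin{proof}
For fixed $h_1,\ldots,h_4$, formula~\eqref{eq:char} shows that the average over $w$ in~\eqref{eq:Phi} is the sum in Lemma~\ref{lem:osc} with
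$$
L_v(Y)=s_v^{-1}ah_1Ah_2Yh_3Bh_4\zeta_v .
$$
For all $v$ we have $|L_v|_v\le C_2\|\zeta\|_{A,B}$, where $C_2\ge1$ depends only on $\mu,a,\ell$.

Let $v$ be a place at which the maximum defining $\|\zeta\|_{A,B}$ is attained. We apply Lemma~\ref{lem:generic} with $\eps=\tau^2/16$ to $h_4,h_3,h_2,h_1$ in turn, with the left factors $B,\xi_v,A,a$ respectively. With probability at least $1-\tau^2/4$ this gives
$$
|L_v(\xi_v)|_v\ge c_2\|\zeta\|_{A,B},
$$
where $c_2>0$ depends only on $\mu,a,\ell$. It remains to apply Lemma~\ref{lem:osc} with $c_2/C_2$, $\tau^2/4$ and $C_2R$ in place of $\delta$, $\eps$ and $R$, and to take $R_1=\max\{1,R_0/c_2\}$.
\end{proof}

\subsection{Rigidity of regular sequences}
Both theorems rest on the following statement.

\begin{proposition}\label{prop:rigid}
The first term of a regular sequence is the Haar measure.
\end{proposition}

\begin{proof}
Let $(\nu_j)$ be regular, with constants $C$ and $\alpha$ in~\eqref{eq:frost}. Suppose that $|\widehat\nu_0(a)|=4\tau>0$ for some $a\ne0$. We show that, for large $k$, a set of $\nu_k$-measure at least $\tau$ is covered by fewer boxes than~\eqref{eq:frost} permits.

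\smallskip
\emph{Step 1: a martingale.}
For $k\in\N$, let $X_k$ have law $\nu_k$ and be independent of the matrices $g_i$. For $0\le j\le k$ put
$$
X_j=g_{j+1}\cdots g_kX_k\qquad\text{and}\qquad M_j=F_j(X_j),
$$
with $F_j$ as in~\eqref{eq:F}. Then $X_j$ has law $\nu_j$, and $M_j$ is the conditional expectation of $\e(aX_0)$ given $g_{j+1},\ldots,g_k,X_k$. The numbers $u_j=\int|F_j|^2d\nu_j$ do not depend on $k$, and
\begin{equation}\label{eq:mart}
\EE|M_j-M_k|^2=u_j-u_k .
\end{equation}
In particular, they decrease to a limit $u_\infty$. Since $|M_k|\le1$ and $|\EE M_k|=4\tau$, we also have
\begin{equation}\label{eq:Mk}
\PP(|M_k|\ge2\tau)\ge2\tau .
\end{equation}

\smallskip
\emph{Step 2: cells.}
Let $\cC_j$ be the box with radii $1/|G_j|_v$. We call a translate of $\Pi(\cC_j)$ a \emph{$j$-cell}. The whole torus is a $0$-cell.

Let $1\le m\le j$ and $h=g_{j-m+1}\cdots g_j$. If $h\zeta\in\cC_{j-m}$, then $\zeta\in\cC_j[C_0^{2m}]$. By Lemma~\ref{lem:box}(i), the full preimage under $h$ of a $(j-m)$-cell is therefore contained in a set
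\begin{equation}\label{eq:window}
y+\Pi\left(\cC_j[C_0^{2m}]\right).
\end{equation}
By Lemma~\ref{lem:box}(iii), the number of $j$-cells needed to cover this set is at most $C_3^m$, where $C_3\ge2$ depends only on $\mu$.

\smallskip
\emph{Step 3: parameters.}
We first choose $\eps>0$ with
\begin{equation}\label{eq:eps}
\eps\left(1+6\tau^{-1}\log C_3\right)\le\alpha\lambda/4 .
\end{equation}
Next we fix $\ell$ so large that $u_\ell-u_\infty\le\eps\tau^2$, that Lemma~\ref{lem:decay} applies, and that Lemma~\ref{lem:generic} applies with $\eps/(2\#S)$. Let $R_1$ be given by Lemma~\ref{lem:decay}.

Applying Lemma~\ref{lem:generic} to $h_2$ and $h_3$, we find $C_4\ge1$ with the following property. For any $N,s_v,\sigma$ satisfying~\eqref{eq:size} and any $A,B$, the random matrix $G=h_1Ah_2wh_3Bh_4$ of~\eqref{eq:Phi} satisfies
\begin{equation}\label{eq:norms}
C_4^{-1}|G|_v\le\frac{|A|_v|B|_v}{|s_v|_v}\le C_4|G|_v\qquad(v\in S)
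\end{equation}
with probability at least $1-\eps$.

By Lemma~\ref{lem:box}(iii) there is $D$ such that, for every box $\cB$, any union of at most $2/\tau^2$ translates of $\cB[C_4R_1]$ is covered by $D$ translates of $\cB$. Only now do we choose $m$, so large that
\begin{equation}\label{eq:m}
2D\le e^{\eps m}.
\end{equation}
We put $R=2C_4C_0^{2m}$ and take $N,s_v,\sigma$ from Lemma~\ref{lem:decay}. Finally, we let $k=Km$ with $K\to\infty$.

\smallskip
\emph{Step 4: good indices.}
We now locate a factor with law $\sigma$ inside the walk. After the first $\ell$ terms, cut the sequence $g_1,g_2,\ldots$ into consecutive blocks of length $\ell+N$. Let $\theta$ be the least value of $\mu^{*N}$ on $\Gamma_N$. If the last $N$ terms of a block have product $w$, we mark the block with probability $\theta\sigma(w)/\mu^{*N}(w)$, using fresh independent randomness. Thus the blocks are marked independently with probability $\theta$, and in a marked block $w$ has law $\sigma$. Let $T$ be the position at which the first marked block ends. It is almost surely finite, and its law does not depend on $k$.

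If $T\le j-2\ell$, we write
$$
G_j=h_1A_jh_2wh_3B_jh_4 .
$$
Here $h_1$ and $h_4$ are the products of the first and the last $\ell$ factors, $h_2w$ is the first marked block, and $h_3$ is the product of the next $\ell$ factors. Conditionally on the value of $T$, the seven matrices in this decomposition are independent of each other and of $g_{j+1},\ldots,g_k,X_k$, and $h_1,\ldots,h_4,w$ have the laws used in~\eqref{eq:Phi}. Hence on this event $\Phi_{A_j,B_j}(X_j)$ is the conditional expectation of
$$
M_\ell=F_\ell(A_jh_2wh_3B_jh_4X_j)
$$
given $T,A_j,B_j,g_{j+1},\ldots,g_k,X_k$. As $M_k$ is a function of $X_k$, Jensen's inequality and~\eqref{eq:mart} give
\begin{equation}\label{eq:stable}
\EE\left(\mathbf 1_{T\le j-2\ell}\,|\Phi_{A_j,B_j}(X_j)-M_k|^2\right)\le u_\ell-u_k\le\eps\tau^2 .
\end{equation}

We call an index $j\in\{m,2m,\ldots,Km\}$ \emph{good} if $T\le j-2\ell$, the inequalities~\eqref{eq:norms} hold for $G_j,A_j,B_j$, and
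$$
|\Phi_{A_j,B_j}(X_j)-M_k|\le\tau .
$$
The other indices are \emph{bad}. By~\eqref{eq:stable}, an index $j$ is bad with probability at most $2\eps+\PP(T>j-2\ell)$. So for large $K$ the expected number of bad indices is at most $3\eps K$. By Markov's inequality, \eqref{eq:Mk} and~\eqref{eq:FK}, for large $K$ the following three conditions hold together with probability at least $\tau$:
\begin{equation}\label{eq:event}
|M_k|\ge2\tau,\qquad \#\{\text{bad indices}\}\le6\eps K/\tau,\qquad |\cC_k|\le e^{-\lambda k/2}.
\end{equation}
We may therefore fix the matrices $g_i$ and the marks in such a way that~\eqref{eq:event} holds for all $X_k$ in a set $E$ with $\nu_k(E)\ge\tau$. The cells and the functions $\Phi_{A_j,B_j}$ are now fixed. For $X_k\in E$ and every good index $j$ we have
$$
|\Phi_{A_j,B_j}(X_j)|\ge\tau .
$$

\smallskip
\emph{Step 5: counting.}
Let $j$ be good for some point of $E$, and write $\Phi=\Phi_{A_j,B_j}$. We claim that the points of a set~\eqref{eq:window} at which $|\Phi|\ge\tau$ are covered by $D$ of the $j$-cells.

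Let $\zeta_1,\ldots,\zeta_J\in\cC_j[C_0^{2m}]$ be such that the points $x_i=y+\Pi(\zeta_i)$ satisfy $|\Phi(x_i)|\ge\tau$, and
$$
\|\zeta_i-\zeta_{i'}\|_{A_j,B_j}\ge R_1\qquad(i\ne i').
$$
By~\eqref{eq:norms} these distances are at most $R$, so Lemma~\ref{lem:decay} gives $|\Phi(x_i-x_{i'})|\le\tau^2/2$ for $i\ne i'$. We have $\Phi(x)=\EE\,\e(bx)$ for a random integer row $b$. Choosing complex numbers $c_i$ of modulus one with $c_i\Phi(x_i)=|\Phi(x_i)|$, we obtain from the Cauchy--Schwarz inequality
$$
J^2\tau^2\le\EE\left|\sum_{i=1}^Jc_i\e(bx_i)\right|^2\le\sum_{i,i'=1}^J|\Phi(x_i-x_{i'})|\le J+\frac{J^2\tau^2}2 .
$$
Thus $J\le2/\tau^2$. Take a maximal such family. By~\eqref{eq:norms}, every $\zeta\in\cC_j[C_0^{2m}]$ with $|\Phi(y+\Pi(\zeta))|\ge\tau$ lies in one of the sets $\zeta_i+\cC_j[C_4R_1]$. The claim follows from the definition of $D$.

We split $E$ into at most $2^K$ parts according to the set of bad indices. For each part we cover the possible values of $X_0,X_m,\ldots,X_k$ in turn, starting from the single $0$-cell. In passing from $j-m$ to $j$, the number of cells is multiplied by at most $D$ if $j$ is good, and by at most $C_3^m$ if $j$ is bad. Hence $E$ is covered by at most $(2D)^KC_3^{6\eps k/\tau}$ of the $k$-cells. By~\eqref{eq:frost}, \eqref{eq:eps}, \eqref{eq:m} and~\eqref{eq:event},
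$$
\tau\le\nu_k(E)\le C\,(2D)^KC_3^{6\eps k/\tau}e^{-\alpha\lambda k/2}\le Ce^{-\alpha\lambda k/4},
$$
which is false for large $k$. So $\widehat\nu_0(a)=0$ for every $a\ne0$.
\end{proof}

\section{Proofs of Main Results}

\subsection{Proof of Theorem~\ref{thm:stat}}
We first show that every irrational point $x$ equidistributes along suitable long intervals of time. Let $b\ge2$ be an upper bound for the integers $Q_{m+1}/Q_m$. For each $q\in\N$ we have
\begin{equation}\label{eq:limsup}
\limsup_{m\to\infty}\|qQ_mx\|>0 .
\end{equation}
Indeed, the terms are positive, and $\|qQ_{m+1}x\|\ge\|qQ_mx\|$ whenever $\|qQ_mx\|<1/(2b)$.

Fix $0<\theta<1/2$ with $\theta\log b\le\lambda/8$. By~\eqref{eq:limsup} there is an increasing sequence of integers $N_i$ with
$$
\|i!\,Q_{N_i}x\|\ge i!\,e^{-\lambda N_i/8}.
$$
If $q\le i$ and $(1-\theta)N_i\le m\le N_i$, then $i!\,Q_{N_i}/(qQ_m)$ is an integer not exceeding $i!\,b^{\theta N_i}$. Therefore
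$$
\|qQ_mx\|\ge e^{-\lambda N_i/4}\ge e^{-\lambda m/2}.
$$
So~\eqref{eq:dioph} holds with $\kappa=\min\{\lambda,\theta\}/2$, when $\cN$ is the set of integers in the intervals
$$
\mathcal I_i=[(1-\theta)N_i,(1-\theta/2)N_i].
$$
By Propositions~\ref{prop:regular} and~\ref{prop:rigid}, for every frequency $a\ne0$ we have
\begin{equation}\label{eq:intervals}
\max_{n\in\mathcal I_i}|F_n(x)|\to0\qquad(i\to\infty).
\end{equation}

Now let $\nu$ be stationary. For $g\in\Gamma$, the point $gx$ is rational if and only if $x$ is. Hence the restrictions of $\nu$ to the rational points and to the irrational points are both fixed by convolution with $\mu$. We may thus assume that $\nu$ gives no mass to the rational points.

Fix $a\ne0$. We apply Birkhoff's ergodic theorem to the stationary Markov chain with initial law $\nu$, and then average over the matrices. This shows that the limit
$$
F(x)=\lim_{N\to\infty}\frac1N\sum_{n\le N}F_n(x)
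$$
exists for $\nu$-almost all $x$, and that $\int F\,d\nu=\widehat\nu(a)$. Where the limit exists, the averages of $F_n(x)$ over the intervals $\mathcal I_i$ also tend to $F(x)$, since their lengths are comparable to their endpoints. By~\eqref{eq:intervals}, $F(x)=0$ almost everywhere. Hence $\widehat\nu(a)=0$, and $\nu$ is the Haar measure.

\subsection{Proof of Theorem~\ref{thm:equi}}
If $\omega(x)<\lambda$, then~\eqref{eq:dioph} holds with $\cN=\N$ and any positive $\kappa<\lambda-\omega(x)$. By Propositions~\ref{prop:regular} and~\ref{prop:rigid}, the Haar measure is the only limit point of $\mu^{*n}*\delta_x$.

If $\omega(x)>\lambda$, then there are $q\in\N$ and a real $\omega>\lambda$ such that $\|qQ_mx\|\le e^{-\omega m}$ for infinitely many $m$. Choose $\kappa>0$ with $\kappa\lambda_\infty<\omega-\lambda$, and for these $m$ put $n=\lceil(1+\kappa)m\rceil$. By~\eqref{eq:FK} and~\eqref{eq:Qn}, with probability tending to $1$ the matrix $G_n/Q_m$ has integer entries and
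$$
\|qG_nx\|\le|G_n/Q_m|_\infty\,\|qQ_mx\|\le e^{(\lambda+\kappa\lambda_\infty-\omega+o(1))m}.
$$
The right-hand side tends to zero. So along this sequence every limit point of $\mu^{*n}*\delta_x$ is supported on the finite set $q^{-1}\Z^d/\Z^d$.

\subsection{Proof of Corollary~\ref{cor:equi}}
If the entries of every matrix in $\Gamma$ have greatest common divisor $1$, then $Q_n=1$ for all $n$. Hence $\omega(x)=0$ for every irrational $x$.

Otherwise $\lambda_p<0$ for some $p$, and $Q_n$ grows exponentially. The point $x$ with first coordinate $\sum_{k\ge1}1/Q_{k!}$ and all other coordinates zero satisfies
$$
0<\|Q_{k!}x\|\ll Q_{k!}/Q_{(k+1)!}
$$
for large $k$. So it is irrational, and $\omega(x)=\infty$ by~\eqref{eq:Qn}.

Finally, Ridout's theorem~\cite{Rid} implies that, for a real irrational algebraic number $\beta$ and any $\eps>0$, we have $\|Q\beta\|\gg_{\beta,\eps}Q^{-\eps}$ for all positive integers $Q$ composed of primes in $S$. Thus $\omega(x)=0$ whenever $x$ has an irrational algebraic coordinate. All three assertions now follow from Theorem~\ref{thm:equi} and Lemma~\ref{lem:pos}.

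\end{document}
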